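\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\def\eps{\epsilon}
\def\HH{\mathbb{H}}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\Acal{\mathcal{A}}
\def\Bcal{\mathcal{B}}
\def\Ccal{\mathcal{C}}
\def\Dcal{\mathcal{D}}
\def\Ecal{\mathcal{E}}
\def\Hcal{\mathcal{H}}
\def\Ical{\mathcal{I}}
\def\Mcal{\mathcal{M}}
\def\Ncal{\mathcal{N}}
\def\Pcal{\mathcal{P}}
\def\uu{\mathbf{u}}
\def\PSL{\mathrm{PSL}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Hyperbolic angles on annuli below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

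\begin{document}

\begin{abstract}
We count lattice points of a cofinite Fuchsian group in an annulus of area $H$ surrounding a hyperbolic disc of area $X$. The conjectured error term in the hyperbolic circle problem would give an asymptotic for $H\geq X^{1/2+\eps}$. We prove that, for almost every pair of centres, \emph{every} large annulus with $H\geq X^{1/4+\eps}$ contains the expected number of points, and that their angles equidistribute. If the centre of the annulus is prescribed, for instance a Heegner point, the same holds for almost every orbit when $H\geq X^{1/3+\eps}$. The proof combines decoupling for the light cone with spacing estimates for the group.
\end{abstract}
\maketitle

\section{Introduction}

Counting the points of a discrete orbit in a large disc is one of the oldest applications of the spectral theory of automorphic forms. Let $\HH$ be the upper half-plane, with distance $\rho$ and area measure $\mu$, and let $\Gamma$ be a discrete subgroup of $G=\PSL(2,\RR)$ of finite covolume $V$. Selberg \cite{Se} (see \cite[Theorem 12.1]{Iw}) showed that the number of $\gamma\in\Gamma$ with $\cosh\rho(z,\gamma w)\leq X$ is $2\pi X/V$, up to smooth terms coming from small eigenvalues and an error $O(X^{2/3})$. The error is conjectured to be $O(X^{1/2+\eps})$, and in general the exponent $1/2$ cannot be lowered \cite{PR}.

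Finer questions concern the points at the edge of the disc. For the modular group and $z=w$ a Heegner point of class number one, the angles of the lattice points equidistribute on almost all non-empty circles. This is due to Chatzakos--Kurlberg--Lester--Wigman \cite{CKLW} for $z=i$ and to Cherubini--Fazzari \cite{CF} in the remaining cases. Both proofs rest on factorisation in a quadratic field. For a typical $w$ there is no such structure, and a circle carries only boundedly many points. The natural question is then how thin an annulus can be while its points still equidistribute.

Let $\theta(\gamma)\in S^1=\RR/2\pi\ZZ$ be the direction at $z$ of the geodesic from $z$ to $\gamma w$. For an arc $I\subseteq S^1$, set
\[
\Ncal_{z,w}(X,H;I):=\#\{\gamma\in\Gamma:\; X<\cosh\rho(z,\gamma w)\leq X+H,\;\theta(\gamma)\in I\}.
\]
The region in question has area $|I|H$ and width about $H/X$. Our main result evaluates this number for all large radii, in a range where it is much smaller than $X^{1/2}$.

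\begin{theorem}\label{thm1}
Let $\Gamma$ be a cofinite Fuchsian group and $\eps>0$. There is $\eta>0$ such that, for almost every $(z,w)\in\HH\times\HH$,
\begin{equation}\label{main}
\Ncal_{z,w}(X,H;I)=\frac{|I|}{V}H+O_{\Gamma,z,w,\eps}(HX^{-\eta})
\end{equation}
for all $X\geq1$, all $X^{1/4+\eps}\leq H\leq X$ and all arcs $I\subseteq S^1$.
\end{theorem}

At the cost of a larger exponent, the centre of the annulus can be prescribed.

\begin{theorem}\label{thm2}
Let $\Gamma$ be a cofinite Fuchsian group and $\eps>0$. There is $\eta>0$ such that, for every $z\in\HH$ and almost every $w\in\HH$, the asymptotic \eqref{main} holds for all $X\geq1$, all $X^{1/3+\eps}\leq H\leq X$ and all arcs $I\subseteq S^1$.
\end{theorem}

Both statements appear to be new even for $I=S^1$. In that case Selberg's bound requires $H$ to exceed $X^{2/3}$, and a power of $\log X$ is saved for Heegner points of different discriminants in \cite{CCLR}. The closest earlier result is due to Chatzakos and Dimakis \cite{CD}. For cocompact groups they prove the conjectured error term when one centre is fixed and the other avoids a null set, and they indicate the changes needed for cofinite groups. Voskou \cite{Vo} treats related counting problems. Subtracting the counts for two discs then gives the range $H\geq X^{1/2+\eps}$. No shorter range follows from the conjecture itself, or from the mean square estimates in the radius \cite{Ch}.

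We stress that our theorems are metric. We do not improve Selberg's exponent for any prescribed pair of centres, and we obtain nothing on the diagonal $z=w$. For the modular group we have $V=\pi/3$, and the theorems give the following.

\begin{corollary}
Let $\Gamma=\PSL(2,\ZZ)$, let $z$ be a Heegner point and fix $\eps>0$ and an arc $I$ of positive length. For almost every $w$, we have $\Ncal_{z,w}(X,H;I)\sim 3|I|H/\pi$ as $X\to\infty$ with $X^{1/3+\eps}\leq H\leq X$. Moreover, for almost every pair $(z,w)\in\HH\times\HH$, consecutive values of $\cosh\rho(z,\gamma w)$ up to $X$ differ by $O(X^{1/4+\eps})$.
\end{corollary}

Our starting point is that, once one centre and the radius are combined into a vector of $\RR^3$, each $\gamma$ is counted on a thin slab whose normal lies on the light cone. There are about $X/H$ annuli to control, so each may be atypical only with probability somewhat less than $H/X$. A second moment bounds this probability by $1/H$, which explains the barrier at $X^{1/2}$. We obtain essentially $1/H^3$ from the sixth moment decoupling theorem of Bourgain and Demeter \cite{BD}. Curvature is used here as it is in the circular maximal theorem \cite{Bo}. The inequality we need, Proposition~\ref{prop:dec}, is a variant of the refined decoupling inequalities in \cite{GIOW,GGGHMW}, and we include a short proof. See \cite{GGM,MO} for other uses of decoupling in incidence problems for slabs and circles.

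Decoupling reduces matters to showing that a sector of aperture $\sqrt{H/X}$ seldom contains many points of the annulus. For Theorem~\ref{thm1} we decouple again, in the other centre, and conclude by counting close pairs in $\Gamma$. For Theorem~\ref{thm2} we use instead a bound of Szemer\'edi--Trotter type for horocycles. Given $z\in\HH$ and $g\in G$, put
\[
\Bcal(n,\delta):=\{x+iy:|x|\leq n,\;|y-1|\leq\delta\},\qquad
M(g;n,\delta):=\#\{\gamma\in\Gamma: g^{-1}\gamma z\in\Bcal(n,\delta)\}.
\]

\begin{proposition}\label{prop:rich}
Fix $z\in\HH$ and $0<\eps<1$. For $n$ sufficiently large, $0<\delta\leq1/4$ and $m\geq n^\eps(1+n\delta)$, we have, with respect to Haar measure,
\[
\meas\{g\in\Gamma\backslash G:\;M(g;n,\delta)\geq m\}\ll_{\Gamma,z,\eps}\frac{n^{2+2\eps}\delta^2}{m^3}.
\]
\end{proposition}

This is a counterpart of the theorem of Guth, Solomon and Wang on well-spaced tubes \cite{GSW}. The proof borrows their idea of thickening the tubes, as well as Wolff's two-ends reduction \cite{Wo}.

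In Section~\ref{S2} we introduce coordinates on $\Gamma$ and prove the spacing estimates. Section~\ref{S3} contains the harmonic analysis, and Section~\ref{S4} the proof of Proposition~\ref{prop:rich}. These are put together in Section~\ref{S5}, where both theorems are proved.

\section{Geometric considerations}\label{S2}

In this section we separate the dependence of $\rho(z,\gamma w)$ on $z$, $\gamma$ and $w$, and then study how close two elements of $\Gamma$ can be.

\emph{Notation.} The parameter $X$ is large, and \emph{dyadic} means a power of $2$ with integer exponent. Implied constants may depend on $\Gamma$, on the compact sets in use and on fixed exponents such as $\eps$.

Let $a_r=\mathrm{diag}(e^{r/2},e^{-r/2})$ and let $k_\alpha\in G$ be the rotation about $i$ through the angle $\alpha$. Write each $\gamma\in\Gamma$ as
\[
\gamma=k_{\alpha}a_rk_{\pi-\beta},\qquad r=r_\gamma\geq0,\quad \alpha=\alpha_\gamma\in S^1,\quad\beta=\beta_\gamma\in S^1.
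\]
Thus $\gamma i=k_\alpha(ie^r)$ and $\gamma^{-1}i=k_\beta(ie^r)$. For $z=k_\varphi(ie^l)$, define vectors in $\RR^3$ by
\[
\uu(z):=(\cosh l,-\sinh l\cos\varphi,-\sinh l\sin\varphi),\qquad \xi(\alpha):=(1,\cos\alpha,\sin\alpha).
\]
Then $\uu(z)\cdot\xi(\alpha)=1/\Im(k_{-\alpha}z)$. Set
\begin{equation}\label{def:L}
L_\gamma=L_\gamma(z,w):=\tfrac12e^{r_\gamma}\,\bigl(\uu(z)\cdot\xi(\alpha_\gamma)\bigr)\bigl(\uu(w)\cdot\xi(\beta_\gamma)\bigr).
\end{equation}
Finally, let $\Theta_z(\alpha)$ be the direction at $z$ of the ray to $k_\alpha\infty$. The map $\Theta_z$ is a diffeomorphism of $S^1$.

\begin{lemma}\label{lem:approx}
For $z,w$ in a fixed compact set, we have
\[
\cosh\rho(z,\gamma w)=L_\gamma+O(1),\qquad \theta(\gamma)=\Theta_z(\alpha_\gamma)+O(e^{-r_\gamma}).
\]
Similarly, the direction of $\gamma^{-1}z$ seen from $w$ is $\Theta_w(\beta_\gamma)+O(e^{-r_\gamma})$.
\end{lemma}

\begin{proof}
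The points $z'=k_{-\alpha}z$ and $w'=k_{\pi-\beta}w$ lie in a fixed compact set, and
\[
\cosh\rho(z,\gamma w)=1+\frac{|z'-e^rw'|^2}{2e^r\Im z'\,\Im w'}=\frac{e^r|w'|^2}{2\,\Im z'\,\Im w'}+O(1).
\]
Since $\Im w'/|w'|^2=\Im(k_{-\beta}w)$, the first claim follows. The geodesic from $z'$ to $e^rw'$ leaves $z'$ at an angle $O(e^{-r})$ with the upward vertical, which gives the second. The third is the second applied to $\gamma^{-1}$.
\end{proof}

We will need the effective equidistribution of angles in full discs \cite{Go,RT}. Combined with Selberg's theorem, it states that, for some $a=a(\Gamma)>0$ and any fixed $z,w$, the number of $\gamma$ with $\cosh\rho(z,\gamma w)\leq Y$ and $\theta(\gamma)\in I$ is $|I|Y/V+O(Y^{1-a})$, uniformly in the arc $I$. We discard the $O(\sqrt Y)$ elements with $e^{r_\gamma}\leq\sqrt Y$ and apply Lemma~\ref{lem:approx}. Assuming $a\leq1/3$, as we may, this gives
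\begin{equation}\label{coarse}
\#\{\gamma\in\Gamma:\;L_\gamma\leq Y,\;\alpha_\gamma\in I\}=\frac{|\Theta_z(I)|}{V}Y+O_{z,w}(Y^{1-a}).
\end{equation}

\subsection{Spacing of group elements}
For a fixed $A\geq2$, put
\[
s_\gamma:=\frac{e^{r_\gamma}}{2X},\qquad \Gamma_X:=\{\gamma\in\Gamma:\;A^{-1}\leq s_\gamma\leq A\},
\]
and let $d(\gamma,\gamma'):=|\alpha_\gamma-\alpha_{\gamma'}|+|\beta_\gamma-\beta_{\gamma'}|+|s_\gamma-s_{\gamma'}|$, with angles compared on $S^1$.

If $\zeta$ lies in a fixed compact set modulo $\Gamma$, then by discreteness the number of $\gamma$ with $\gamma\zeta$ in a given region is at most a constant times the area of the unit neighbourhood of that region. In particular, for any arc $J$,
\begin{equation}\label{sector}
\#\{\gamma\in\Gamma_X:\alpha_\gamma\in J\}+\#\{\gamma\in\Gamma_X:\beta_\gamma\in J\}\ll1+X|J|.
\end{equation}

We recall three further standard facts (see \cite[Chapters 2 and 10]{Iw}). There are finitely many elliptic conjugacy classes. The lengths of closed geodesics are bounded below, and the primitive lengths $\ell_0$ of the hyperbolic classes with $|\tr|\leq U$ have sum $O(U^2)$. Up to sign, the parabolic elements are the maps
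\begin{equation}\label{parabolic}
x\mapsto x+j\det(v,x)v,\qquad j\in\ZZ\setminus\{0\},
\end{equation}
where $v$ runs over a $\Gamma$-invariant subset of $\RR^2\setminus\{0\}$ having $O(Y^2)$ elements of length at most $Y$, for every $Y>0$. In particular $|v|\gg1$. Hence, if $\kappa$ is the matrix \eqref{parabolic}, then
\begin{equation}\label{parsep}
\|\kappa\gamma-\gamma\|=|j|\,|v|\,|\gamma^{-1}v|\gg1\qquad(\gamma\in\Gamma).
\end{equation}

\begin{lemma}\label{lem:trace}
For $Y,U\geq2$, the number of $\kappa\in\Gamma$ with $\|\kappa\|\leq Y$ and $|\tr\kappa|\leq U$ is $O(YU+Y\log Y)$.
\end{lemma}

\begin{proof}
A parabolic $\kappa$ has $|j||v|^2\ll Y$, so there are $O(Y\log Y)$ of them. Otherwise write $\kappa=h\kappa_0h^{-1}$, with $\kappa_0$ a representative of the conjugacy class. Then $\kappa_0$ displaces $h^{-1}i$ by a distance $\rho$ with $\sinh(\rho/2)\ll Y$.

If $\kappa_0$ is elliptic, this confines $h^{-1}i$ to a disc of area $O(Y)$. If $\kappa_0$ is hyperbolic with translation length $\ell$, then $\sinh(\rho/2)=\sinh(\ell/2)\cosh D$, where $D$ is the distance from $h^{-1}i$ to the axis. Thus $\cosh D\ll Y/|\tr\kappa_0|$. Modulo the centraliser of $\kappa_0$, the unit neighbourhood of this region has area $O(\ell_0Y/|\tr\kappa_0|)$. The sum over the classes is $O(YU)$.
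\end{proof}

\begin{lemma}\label{lem:spacing}
Let $X^{-1/2}\ll\sigma,\tau\ll1$. Call $\gamma,\gamma'\in\Gamma_X$ \emph{$(\sigma,\tau)$-close} if $d(\gamma,\gamma')\leq\sigma$ and $|\beta_\gamma-\beta_{\gamma'}|\leq\tau$.\\
$(i)$ Distinct elements of $\Gamma_X$ satisfy $d(\gamma,\gamma')\gg X^{-1/2}$.\\
$(ii)$ Each $\gamma\in\Gamma_X$ is $(\sigma,\tau)$-close to $O(X\sigma\tau)$ elements.\\
$(iii)$ There are $O(X^2\sigma^2\tau\log^2X)$ pairs of distinct $(\sigma,\tau)$-close elements.
\end{lemma}

\begin{proof}
We choose the signs of the matrices so that $\|\gamma'-\gamma\|\ll d(\gamma,\gamma')\sqrt X$ and put $\kappa=\gamma'\gamma^{-1}$. In $(ii)$ and $(iii)$ we may assume $\tau\leq\sigma$.

$(i)$ We have $2-\tr\kappa=\det(\gamma'-\gamma)$. If $d(\gamma,\gamma')\sqrt X$ is small enough, then $\kappa$ has trace $2$, since $2$ is isolated in the set of traces. This contradicts \eqref{parsep}.

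$(ii)$ Let $\zeta_1=k_{\alpha_\gamma}(i/\sigma)$ and $\zeta_2=k_{\beta_\gamma}(i/\tau)$. If $\gamma'$ is close to $\gamma$, then $k_{-\alpha_{\gamma'}}\zeta_1$ and $k_{\pi-\beta_{\gamma'}}\zeta_2$ are at bounded distance from $i/\sigma$ and $i\tau$, respectively. Therefore
\[
\rho(\zeta_1,\gamma'\zeta_2)\leq D,\qquad\text{where }e^D\asymp X\sigma\tau.
\]
Fix a $\Gamma$-invariant family of disjoint horoballs at the cusps, whose complement is compact modulo $\Gamma$. If $\zeta_2$ lies in none of them, the area bound gives $O(e^D)$ choices for $\gamma'$. Suppose then that $\zeta_2$ lies in the horoball $\Hcal$.

The elements with $\zeta_1\in\gamma'\Hcal$ lie in one coset of a cyclic parabolic group. By \eqref{parsep}, up to sign they form a progression of matrices with step $\gg1$. So they contribute $O(\sigma\sqrt X)=O(X\sigma\tau)$.

Next, for $j\geq0$, there are $O(e^j)$ horoballs of the family which do not contain $\zeta_1$ and are at distance $t\in[j,j+1)$ from it, since they contain disjoint unit discs within distance $j+3$ of $\zeta_1$. Suppose $\gamma'\Hcal$ is a given one of these. Choose coordinates in which $\gamma'\Hcal=\{\Im\zeta>1\}$ and $\zeta_1=ie^{-t}$. Then $\gamma'\zeta_2=x+iy$, where $y\geq1$ depends only on $\zeta_2$ and $x$ runs over a progression with step $\asymp1$. From $\cosh D\geq(x^2+y^2)e^t/2y$ we obtain $e^j\ll e^D/y$ and $|x|\ll(ye^{D-j})^{1/2}$. The total contribution is
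\[
\ll\sum_{e^j\ll e^D/y}e^j(ye^{D-j})^{1/2}\ll e^D.
\]

$(iii)$ Since $\|a_rk_\varphi a_{-r}\|\ll1+e^r|\varphi|$, we have $\|\kappa-1\|\asymp Y$ for some dyadic $Y$ with $1\leq Y\ll X\tau$. The unit vector $e=k_{\alpha_\gamma}(1,0)^t$ is the image under $\gamma$ of a vector of length $e^{-r_\gamma/2}$. Hence
\[
|(\kappa-1)e|\ll\sigma,\qquad |2-\tr\kappa|=|\det(\kappa-1)|\ll\sigma Y.
\]
By Lemma~\ref{lem:trace}, there are $O(\sigma Y^2+Y\log X)$ choices for $\kappa$. Given $\kappa$, the first inequality confines $\alpha_\gamma$ to an arc of length $O(\sigma/Y)$. As $X\sigma/Y\gg1$, \eqref{sector} leaves $O(X\sigma/Y)$ choices for $\gamma$. Summing over $Y$ gives $O(X^2\sigma^2\tau+X\sigma\log^2X)$, which suffices since $X\sigma\tau\gg1$.
\end{proof}

\section{Slabs and the light cone}\label{S3}

In this section we prove two inequalities for arbitrary families of slabs with normals on the light cone.

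Fix a small $\nu>0$ and let $R\asymp X^\nu$ be dyadic. Fix compact sets $\Omega,\Omega'\subset\RR^3$, with $\Omega$ in the interior of $\Omega'$. Let $\Pcal$ be a family of $O(X)$ vectors $p=s_p\xi(\beta_p)$ with $s_p\asymp1$, repetitions being allowed. For an arc $J$, define
\[
N_J(x;\delta):=\#\{p\in\Pcal:\;\beta_p\in J,\;|p\cdot x-1|\leq\delta\},
\]
and write $N=N_{S^1}$. For $\delta\leq1$, let $\Acal(\delta)$ be a partition of $S^1$ into $\lceil\delta^{-1/2}\rceil$ equal arcs. Given coefficients $c_p\in\{0,1\}$ and a function $f$ on $\RR$, set
\[
F[f,\delta](x):=\sum_{p\in\Pcal}c_pf\Bigl(\frac{p\cdot x-1}{\delta}\Bigr).
\]

The following is the case $n=3$, $p=6$ of the decoupling theorem for the cone, after a linear change of variables and a splitting into boundedly many pieces.

\begin{lemma}[{\cite[Theorem 1.2]{BD}}]\label{lem:BD}
Let $C\geq1$ and $\eps>0$. Suppose that $f_1,\dots,f_K\in L^6(\RR^3)$ and that $\widehat{f_k}$ is supported within distance $CK^{-2}$ of
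\[
\{t(1,b,b^2):\;C^{-1}\leq|t|\leq C,\;(k-1)/K\leq b\leq k/K\}.
\]
Then $\|\sum_kf_k\|_6^6\ll_{C,\eps}K^\eps(\sum_k\|f_k\|_6^2)^3$.
\end{lemma}

\begin{proposition}\label{prop:dec}
Let $\psi$ lie in a bounded set of Schwartz functions, with $\widehat\psi$ supported in $\{1/2\leq|t|\leq2\}$. For $X^{-1}\leq\delta\leq R^{-1}$ and $\Lambda\geq1$, we have
\[
\int_{\{x\in\Omega:\,N(x;R\delta)\leq\Lambda\}}|F[\psi,\delta](x)|^6dx
\ll R\Lambda^2\biggl(\sum_{J\in\Acal(R\delta)}\int_{\Omega'}\min\bigl(N_J(x;R\delta),\Lambda\bigr)^4dx+X^{-10}\biggr).
\]
\end{proposition}

\begin{proof}
Splitting $\Pcal$ into four parts and rotating, we may assume $0\leq\beta_p<\pi/2$. Put $b_p=\tan(\beta_p/2)\in[0,1)$. After a fixed linear change of variables, we have $p\cdot x=s'_p\,x(b_p)$ with $s'_p\asymp1$, where $x$ is identified with the polynomial $x(b)=x_0+x_1b+x_2b^2$.

Let $K=\lfloor R^{1/4}\rfloor$ and let $B$ be a constant, large in terms of $\nu$. For an interval $T\subseteq[0,1)$, let $F_T$ be the part of $F[\psi,\delta]$ with $b_p\in T$, and put
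\[
W_T(x):=\sum_{b_p\in T}\Bigl(1+\frac{|p\cdot x-1|}{K^2\delta}\Bigr)^{-B},\qquad
\omega_T(x):=\frac{(1+K^2\dist(x,\Omega))^{-B}}{(1+W_T(x)/\Lambda)^{4}},
\]
\[
\Ical(T):=\int_{\RR^3}\frac{|F_T|^6}{W_T^2}\,\omega_T\,dx.
\]
Intervals containing no $b_p$ are ignored. We claim that, if $|T|\geq K^2\sqrt\delta$ and $T$ is cut into $K$ equal intervals $T_k$, then for any $\eps>0$
\begin{equation}\label{step}
\Ical(T)\ll K^\eps\sum_k\Ical(T_k).
\end{equation}

Let $T=[b_0,b_0+|T|)$. While proving \eqref{step}, we use as coordinates on $\RR^3$ the coefficients of the polynomial $\delta^{-1}x(b_0+|T|b)$. In these coordinates the Fourier transform of $F_{T_k}$ is supported on the $k$-th piece of the cone in Lemma~\ref{lem:BD}. A vector of length $1$ in the new coordinates changes each $p\cdot x$ with $b_p\in T$ by $O(\delta)$, and has length $O(\delta|T|^{-2})=O(K^{-4})$ in the old ones. Hence each of the functions $U=W_T,W_{T_k},\omega_T$ satisfies
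\begin{equation}\label{slow}
U(x)\ll(1+|x-y|/K^2)^{5B}\,U(y).
\end{equation}

Take a Schwartz function $q$ on $\RR^3$ with $|q|\geq1$ on the unit ball and $\widehat q$ supported in the unit ball. Put $q_y(x)=q((x-y)/K^2)$. By Lemma~\ref{lem:BD}, H\"older's inequality and the identity $W_T=\sum_kW_{T_k}$,
\[
\|F_Tq_y\|_6^6\ll K^\eps\Bigl(\sum_k\|F_{T_k}q_y\|_6^2\Bigr)^3\leq K^\eps W_T(y)^2\sum_k\frac{\|F_{T_k}q_y\|_6^6}{W_{T_k}(y)^2}.
\]
We multiply by $K^{-6}\omega_T(y)W_T(y)^{-2}$ and integrate over $y$. By \eqref{slow}, for $W=W_T$ or $W_{T_k}$,
\[
K^{-6}\int\frac{\omega_T(y)}{W(y)^2}|q_y(x)|^6dy\asymp\frac{\omega_T(x)}{W(x)^2}.
\]
Since $\omega_T\leq\omega_{T_k}$, we obtain \eqref{step}.

Starting from $[0,1)$, we apply \eqref{step} with $\eps=\nu/4$ until $|T|<K^2\sqrt\delta$. This takes $O(1/\nu)$ steps and costs a factor $O(R^{1/2})$ in total. For the final intervals, we use
\[
|F_T|\ll W_T\leq\#\{p:\;b_p\in T,\;|p\cdot x-1|\leq R\delta\}+X^{-20}.
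\]
The integrand of $\Ical(T)$ is thus $\ll\min(W_T,\Lambda)^4(1+K^2\dist(x,\Omega))^{-B}$, and the complement of $\Omega'$ contributes $O(X^{-20})$. Each final interval meets $O(1)$ arcs of $\Acal(R\delta)$, and each arc meets $O(K)$ intervals. Finally, on the domain of integration in the statement we have $W_{[0,1)}\leq2\Lambda$, so the integral to be estimated is $O(\Lambda^2\Ical([0,1)))$.
\end{proof}

To pass from oscillating functions to counting functions, fix a Schwartz function $\phi\geq0$ with $\int\phi=1$, $\phi>0$ on $[-1,1]$ and $\widehat\phi$ supported in $[-1,1]$. Fix also $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $j\geq0$, define
\[
\widehat{\psi_j}(t)=\widehat\phi(2^{-j}t)(\chi(t)-\chi(2t)),\qquad\widehat{\phi_j}(t)=\widehat\phi(2^{-j}t)\chi(t).
\]
These functions form a bounded set in the Schwartz space. Proposition~\ref{prop:dec} applies to each $\psi_j$, and $\int\phi_j=1$. Comparing Fourier transforms gives, for $k\geq0$,
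\begin{equation}\label{LP}
F[\phi,\delta]=\sum_{0\leq j<k}2^{-j}F[\psi_j,2^j\delta]+2^{-k}F[\phi_k,2^k\delta].
\end{equation}

\begin{proposition}\label{prop:L4}
Let $\delta$ be dyadic with $X^{-1}\leq\delta\leq R^{-1}$. Then, with $\Delta$ running over dyadic numbers,
\[
\int_\Omega N(x;\delta)^4dx\ll R^8\biggl((\delta|\Pcal|)^4+\sum_{\delta\leq\Delta\leq1}\Bigl(\frac\delta\Delta\Bigr)^4\sum_{J\in\Acal(\Delta)}\int_{\Omega'}N_J(x;\Delta)^4dx+X^{-10}\biggr).
\]
\end{proposition}

\begin{proof}
Take all $c_p=1$ and denote the sum over $J$ by $\Mcal(\Delta)$. Consider $x\in\Omega$ with $N(x;\delta)\geq1$. Let $D(x)$ be the maximum of $N(x;\Delta)/\Delta$ over dyadic $\Delta\geq\delta$, so that $N(x;\delta)\leq\delta D(x)$. For a large constant $C$, the points with $D(x)\leq CR|\Pcal|$ are accounted for by the first term.

At any other point, the maximum is attained at some $\Delta_0<1/R$. We have $F[\phi,\Delta_0](x)\gg D(x)\Delta_0$. We apply \eqref{LP} with $2^k\Delta_0=1/R$. Its last term is $O(R\Delta_0|\Pcal|)$, so there are $j$ and $\Delta=2^j\Delta_0\leq1/R$ such that
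\[
|F[\psi_j,\Delta](x)|\gg\frac{D\Delta}{\log X},\qquad N(x;R\Delta)\leq2DR\Delta,
\]
where $D$ is dyadic and $D\leq D(x)<2D$. By Proposition~\ref{prop:dec}, the points with given $D,j,\Delta$ contribute
\[
\ll(\delta D)^4\Bigl(\frac{\log X}{D\Delta}\Bigr)^6R(DR\Delta)^2\bigl(\Mcal(R\Delta)+X^{-10}\bigr)
=R^7(\log X)^6\Bigl(\frac{\delta}{R\Delta}\Bigr)^4\bigl(\Mcal(R\Delta)+X^{-10}\bigr).
\]
Each of $D,j,\Delta$ takes $O(\log X)$ values, and the result follows.
\end{proof}

\section{Rich horocycles: Proof of Proposition \ref{prop:rich}}\label{S4}

In this section $z$ is fixed. We normalise Haar measure so that $\int_Gf(g^{-1}z)\,dg=\int_\HH f\,d\mu$. In particular, $M(g;n,\delta)$ has integral $O(n\delta)$ over $\Gamma\backslash G$. We begin with a second moment estimate.

\begin{lemma}\label{lem:var}
There is a constant $C_1$ such that, for $n\geq2$ and $0<\Delta\leq1/4$,
\[
\int_{\{g\in\Gamma\backslash G:\,M(g;n,\Delta)\geq C_1n\Delta\}}M(g;n,\Delta)^2dg\ll n\Delta\log^3n.
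\]
\end{lemma}

\begin{proof}
Let $f$ be smooth and lie between the indicator functions of $\Bcal(n,\Delta)$ and $\Bcal(2n,2\Delta)$. Let $u_j$ be real orthonormal eigenfunctions of the Laplacian on $\Gamma\backslash\HH$, with eigenvalues $\lambda_j=1/4+t_j^2$. Put
\[
\widetilde M(g)=\sum_{\gamma\in\Gamma}f(g^{-1}\gamma z),\qquad c_j(g)=\int_\HH f(g^{-1}\zeta)u_j(\zeta)\,d\mu(\zeta),\qquad E(g)=\sum_{\lambda_j<1/4}c_j(g)u_j(z).
\]
It suffices to prove the following two statements:
\begin{equation}\label{two}
\int_{\Gamma\backslash G}|\widetilde M-E|^2dg\ll n\Delta\log^3n;\qquad E(g)\ll n\Delta\ \text{ if }M(g;n,\Delta)\geq1.
\end{equation}

The function $k(\zeta,\zeta')=\int_Gf(g^{-1}\zeta)f(g^{-1}\zeta')\,dg$ is a smooth positive definite point-pair invariant, supported in $\rho(\zeta,\zeta')\leq r$ with $r\asymp\log n$. Its Selberg transform $h$ is therefore non-negative on $\RR$ and of exponential type at most $r$. Moreover,
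\[
\frac1{4\pi}\int_\RR h(t)\,t\tanh(\pi t)\,dt=k(z,z)\ll n\Delta.
\]
By unfolding, $\|\widetilde M\|_2^2=\sum_\gamma k(z,\gamma z)$ and $\langle\widetilde M,c_j\rangle=h(t_j)u_j(z)$, while the $c_j$ are orthogonal with $\|c_j\|_2^2=h(t_j)$. The pre-trace formula \cite[Theorem 7.4]{Iw} thus shows that $\|\widetilde M-E\|_2^2$ is the integral of $h$ against the tempered spectral measure at $z$, Eisenstein series included. By the local Weyl law, this measure gives mass $O(1+|T|)$ to $[T,T+1]$.

Since $h$ equals its convolution with $r\varphi(r\,\cdot)$ for a fixed Schwartz function $\varphi$, we deduce
\[
\|\widetilde M-E\|_2^2\ll rY,\qquad\max_\RR h\ll rY,\qquad\text{where }Y=\int_\RR h(t)(1+|t|)\,dt.
\]
For a small constant $c$, the range $|t|\leq c/r$ contributes at most $Y/2$ to $Y$. Outside it we have $1+|t|\ll r^2t\tanh(\pi t)$. So $Y\ll r^2n\Delta$, which proves the first part of \eqref{two}.

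The second part is trivial if $\Gamma$ is cocompact. Otherwise, the finitely many $u_j$ with $\lambda_j<1/4$ are $O(y_\Gamma^{\,b})$ for some $0\leq b<1/2$, where $y_\Gamma$ is the invariant height of \cite{Iw}. Let $S$ be the image under $g$ of a horizontal segment of $\Bcal(2n,2\Delta)$. It is enough to show that the proportion of $S$ on which $y_\Gamma>Z$ is $O(Z^{-1/2})$.

If $M(g;n,\Delta)\geq1$, then $S$ passes within bounded distance of $\Gamma z$. For a large constant $Z_0$, the set $\{y_\Gamma>Z_0\}$ is a disjoint union of horoballs, none of which contains $S$. In one of these, the height of $g(x+iy)$ has the form $|c(x+iy)+d|^{-2}$, with $c,d$ real. If it exceeds $Z\geq4Z_0$ somewhere on $S$, then $c\neq0$ and it exceeds $Z_0$ for $x$ in an interval of length at least $Z_0^{-1/2}/(2|c|)$. On the other hand, it exceeds $Z$ on an interval of length at most $2Z^{-1/2}/|c|$. Summing over the horoballs completes the proof.
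\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rich}]
Suppose $M(g;n,\delta)\geq m$, and consider the points counted, with multiplicity. Among the intervals $[j\ell,(j+1)\ell)$, with $j\in\ZZ$ and $\ell$ dyadic, $1\leq\ell\leq2n$, choose one that maximises $m_1\ell^{-\eps/2}$. Here $m_1$ is the number of points with real part in the interval. Then
\[
m_1\geq m_0:=\tfrac14mn^{-\eps/2}\geq\tfrac14n^{\eps/2}(1+n\delta).
\]
By discreteness $m_1\ll\ell$, so $\ell$ is large. Fix a dyadic constant $c$ with $3c^{\eps/2}\leq1/2$. By maximality, an interval of length $2c\ell$ contains the real parts of at most $m_1/2$ of our points.

Let $\Ecal_\ell$ be the set of $g$ for which at least $m_0^2/2$ ordered pairs of points $g^{-1}\gamma z\in\Bcal(\ell,\delta)$ have real parts at least $c\ell$ apart. We have shown that our $g$ lies in the right translate of some $\Ecal_\ell$ by one of $O(n/\ell)$ horizontal translations. The measure to be estimated is therefore
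\begin{equation}\label{twoends}
\ll\sum_{m_0\ll\ell\leq2n}\frac n\ell\meas\Ecal_\ell.
\end{equation}

Put $\Delta=c'm_0/\ell$, where $c'$ is a small constant. Then $\Delta\geq\delta$ for large $n$, and $\Delta$ can be made as small as we please through the choice of $c'$. For $|s|,|t|\leq\Delta$, define $h_{s,t}\in G$ by
\[
h_{s,t}\zeta=\frac{e^t\zeta}{1+s\zeta/\ell},\qquad\text{so that}\qquad\log\Im(h_{s,t}\zeta)=t+\log\Im\zeta-2\log|1+s\zeta/\ell|.
\]
If $h_{s,t}\zeta\in\Bcal(\ell,\delta)$, then $\zeta\in\Bcal(2\ell,C\Delta)$ for an absolute constant $C$, and $\Re(h_{s,t}\zeta)=\Re\zeta+O(\Delta\ell)$. Hence $gh_{s,t}^{-1}\in\Ecal_\ell$ implies that at least $m_0^2/2$ pairs $\zeta,\zeta'$ of points counted by $M'(g):=M(g;2\ell,C\Delta)$ satisfy
\begin{equation}\label{pair}
|\Re\zeta-\Re\zeta'|\geq c\ell/2,\qquad h_{s,t}\zeta,\;h_{s,t}\zeta'\in\Bcal(\ell,\delta).
\end{equation}
In particular $M'(g)\geq m_0/2$.

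For a fixed such pair, the difference $\log\Im(h_{s,t}\zeta)-\log\Im(h_{s,t}\zeta')$ does not depend on $t$, and its derivative in $s$ is $-2\Re(\zeta-\zeta')/\ell+O(\Delta)$, which is bounded away from zero. So \eqref{pair} holds for a set of $(s,t)$ of area $O(\delta^2)$. Averaging over $s,t$ and using the invariance of Haar measure, we obtain
\[
\meas\Ecal_\ell\ll\frac{\delta^2}{\Delta^2m_0^2}\int_{\{M'\geq m_0/2\}}M'(g)^2dg\ll\frac{\delta^2\ell\log^3n}{\Delta m_0^2}\ll\frac{\ell^2\delta^2\log^3n}{m_0^3}.
\]
Here Lemma~\ref{lem:var} applies because $m_0/2\geq2C_1C\ell\Delta$ for small $c'$. Inserting this in \eqref{twoends} proves the proposition.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{S5}

In \S\ref{S5.1} we estimate the right-hand side of Proposition~\ref{prop:dec} for the slabs that come from $\Gamma$, first with both centres varying and then with one centre fixed. The theorems are deduced in \S\ref{S5.2}.

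\subsection{Preliminary results}\label{S5.1}
Let $\Ccal=\{t\uu(z):t>0,\,z\in\HH\}$ be the interior of the light cone. Lebesgue measure on $\Ccal$ is $t^2dt\,d\mu(z)$. For $u,v\in\Ccal$, put
\[
\Phi_\gamma(u,v):=s_\gamma\bigl(u\cdot\xi(\alpha_\gamma)\bigr)\bigl(v\cdot\xi(\beta_\gamma)\bigr),\qquad\text{so that}\qquad\Phi_\gamma(t_1\uu(z),t_2\uu(w))=\frac{t_1t_2L_\gamma(z,w)}{X}.
\]
When one of $u,v$ is fixed in a compact subset of $\Ccal$, the functions $\Phi_\gamma$, $\gamma\in\Gamma_X$, are linear forms in the other of the kind considered in Section~\ref{S3}. Write
\[
N_J(u,v;\delta):=\#\{\gamma\in\Gamma_X:\;\beta_\gamma\in J,\;|\Phi_\gamma(u,v)-1|\leq\delta\}.
\]

\begin{lemma}\label{lem:both}
Let $\Omega\subset\Ccal$ be compact and let $\delta$ be dyadic with $X^{-3/4}\leq\delta\leq R^{-1}$. Then
\[
\sum_{J\in\Acal(\delta)}\iint_{\Omega\times\Omega}N_J(u,v;\delta)^4\,du\,dv\ll R^9\bigl(X\delta+(X\delta)^4\delta^{21/20}\bigr).
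\]
\end{lemma}

\begin{proof}
For fixed $v$ and $J$, we apply Proposition~\ref{prop:L4} in the variable $u$, with $\Omega'\subset\Ccal$, to the elements with $\beta_\gamma\in J$. By \eqref{sector} there are $O(X\sqrt\delta)$ of them, so the terms $(\delta|\Pcal|)^4$ have sum $O((X\delta)^4\delta^{3/2})$. Let $N_{I,J}$ be defined as $N_J$ with the additional condition $\alpha_\gamma\in I$. It remains to show that, for $\delta\leq\Delta\leq1$,
\begin{equation}\label{boxes}
\sum_{I\in\Acal(\Delta)}\sum_{J\in\Acal(\delta)}\iint N_{I,J}(u,v;\Delta)^4\ll X\Delta+(X\Delta)^4\delta^{21/20}\log^3X.
\end{equation}
Here and below the integrals are over $\Omega'\times\Omega'$. Put $\sigma=\sqrt\Delta$ and $\tau=\sqrt\delta$.

Say that $\gamma$ is \emph{active} at $(u,v)$ if $|\Phi_\gamma(u,v)-1|\leq\Delta$. This happens on a set of measure $O(\Delta)$. If $\gamma$ and $\gamma'$ are active at the same point, then
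\begin{equation}\label{lip}
d(\gamma,\gamma')\ll\Delta+|\alpha_\gamma-\alpha_{\gamma'}|+|\beta_\gamma-\beta_{\gamma'}|.
\end{equation}
Two slabs of thickness $O(\Delta)$ meeting at an angle $\varphi$ intersect, inside a bounded region, in volume $O(\Delta^2/\varphi)$. We apply this in $u$ or in $v$, unless the term $\Delta$ dominates in \eqref{lip}. In all cases, distinct $\gamma,\gamma'$ are active together on a set of measure $O(\Delta^2/d(\gamma,\gamma'))$.

Partition $\Gamma_X$ into cells $Q$ by prescribing $I$, $J$ and an interval of length $\sigma$ for $s_\gamma$. Let $N_Q$ be the number of active elements of $Q$. By \eqref{lip}, each value of $N_{I,J}$ involves only $O(1)$ cells, so we may replace the left-hand side of \eqref{boxes} by $\sum_Q\iint N_Q^4$. Set $P_Q=\iint N_Q(N_Q-1)$. Then
\begin{equation}\label{cells}
\sum_Q\iint N_Q^4\ll X\Delta+\sum_Q(\sup N_Q)^2P_Q.
\end{equation}
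We sort pairs by the dyadic size of $d(\gamma,\gamma')$, which satisfies $X^{-1/2}\ll d\ll\sigma$. Lemma~\ref{lem:spacing} then gives
\begin{equation}\label{PQ}
|Q|\ll X\sigma\tau,\qquad P_Q\ll(X\Delta)^2\sigma\tau^2\log X,\qquad\sum_QP_Q\ll(X\Delta)^2\sigma\tau\log^2X.
\end{equation}
So the last sum in \eqref{cells} is
\begin{equation}\label{crude}
\ll(X\sigma\tau)^2(X\Delta)^2\sigma\tau\log^2X=(X\Delta)^4\,\delta\,\frac\tau\sigma\log^2X.
\end{equation}

Let $\lambda=1/\lceil\delta^{-1/10}\rceil$. If $\sigma>\lambda$, then \eqref{crude} implies \eqref{boxes}. Assume $\sigma\leq\lambda$, and call $Q$ \emph{heavy} if $\sup N_Q\geq m:=\lambda^{1/4}X\sigma\tau$. For the cells that are not heavy, \eqref{crude} improves by a factor $\lambda^{1/2}$, as required.

In a heavy cell, take at least $m$ elements that are active at one point, and cut $I\times J$ into $\lambda^{-2}$ equal rectangles similar to it. Since $X\delta\geq\delta^{-1/3}$, the number $m\lambda^2$ is large. Hence $\gg m^2\lambda^2$ pairs of distinct elements share a rectangle. By \eqref{lip} and $\Delta\leq\lambda\sigma$, these pairs are $(C\lambda\sigma,C\lambda\tau)$-close for some constant $C$. As $\lambda\tau\gg X^{-1/2}$, Lemma~\ref{lem:spacing}~$(iii)$ shows that the number of heavy cells is
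\[
\ll\frac{X^2\lambda^3\sigma^2\tau\log^2X}{m^2\lambda^2}=\frac{\lambda^{1/2}\log^2X}{\tau}.
\]
By the middle bound in \eqref{PQ}, the sum of $P_Q$ over heavy cells is $O(\lambda^{1/2}(X\Delta)^2\sigma\tau\log^3X)$. Thus for these cells \eqref{crude} improves by a factor $\lambda^{1/2}\log X$, which proves \eqref{boxes}.
\end{proof}

\begin{lemma}\label{lem:one}
Fix $z\in\HH$ and a compact set $\Omega\subset\Ccal$. For $X^{-1}\leq\delta\leq R^{-1}$ and $\Lambda\geq1$,
\[
\sum_{J\in\Acal(\delta)}\int_\Omega\min\bigl(N_J(\uu(z),v;\delta),\Lambda\bigr)^4dv\ll R^3\bigl(X\delta+(X\delta)^4\delta^{3/2}+(X\delta)^2\delta^{1/2}\Lambda\bigr).
\]
\end{lemma}

\begin{proof}
Write $v=t\uu(w)$, fix $t\asymp1$ and put $e^r=2X/t$. Let $g_{w,\vartheta}\in G$ send $i$ to $w$ and the downward direction at $i$ to the direction $\vartheta$. Let $\vartheta\in\Theta_w(J)$ and $g=g_{w,\vartheta}a_{-r}$, so that $g^{-1}w=ie^r$.

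Suppose that $\gamma$ is counted by $N_J(\uu(z),v;\delta)$. By Lemma~\ref{lem:approx}, the point $x+iy=g^{-1}\gamma^{-1}z$ is at distance $r+O(\delta)$ from $ie^r$, in a direction within $O(\sqrt\delta)$ of the downward vertical. Hence $|x|\ll X\sqrt\delta$ and $y\ll X\sqrt\delta$. The identity $\cosh\rho(x+iy,ie^r)=(x^2+y^2+e^{2r})/2ye^r$ then gives $y=1+O(\delta)$. Therefore, for a suitable constant $C$,
\[
N_J(\uu(z),v;\delta)\leq M(g):=M(g;n,C\delta),\qquad n=CX\sqrt\delta.
\]
The arcs $\Theta_w(J)$ are disjoint and have length $\asymp\sqrt\delta$, and $d\mu(w)\,d\vartheta$ is a Haar measure on $G$. We average over $\vartheta\in\Theta_w(J)$, sum over $J$ and integrate over $w$ and $t$. By right invariance, the sum in the statement is
\[
\ll\delta^{-1/2}\int_{\Gamma\backslash G}\min(M(g),\Lambda)^4dg.
\]
The values $M(g)\leq n^\nu(1+Cn\delta)$ contribute $O(R^3(1+n\delta)^3n\delta)$ to the last integral. By Proposition~\ref{prop:rich} with $\eps=\nu$ and a dyadic summation, the larger values contribute $O(R^2n^2\delta^2\Lambda)$. Since $n\delta\asymp X\delta^{3/2}$, the lemma follows.
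\end{proof}

\subsection{Proof of the theorems}\label{S5.2}
We treat both theorems at once, setting $b=1/4$ for Theorem~\ref{thm1} and $b=1/3$ for Theorem~\ref{thm2}. In the second case $z$ is fixed, and measures refer to $w$ alone. We may assume that $\eps\leq1/3$ and that $z,w$ lie in a fixed closed disc $\Dcal$. Choose $A$ so that $\Gamma_X$ contains every $\gamma$ with $X/4\leq L_\gamma(z,w)\leq16X$ for some $z,w\in\Dcal$.

Let $X$ be dyadic. With $a$ as in \eqref{coarse}, take $\nu=\min(\eps,a/20)/100$ and choose dyadic numbers
\[
\delta_0\asymp X^{b-1+\eps/2},\qquad\delta_1\asymp X^{-a/2}.
\]
Let $I$ run over the $O(R^2)$ arcs with endpoints in $2\pi\ZZ/R$, including $S^1$. For $t>0$, put
\[
N(t;\delta)=\#\Bigl\{\gamma\in\Gamma_X:\Bigl|\frac{tL_\gamma}X-1\Bigr|\leq\delta\Bigr\},\qquad
F_I[f,\delta](t)=\sum_{\substack{\gamma\in\Gamma_X\\\alpha_\gamma\in I}}f\Bigl(\frac{tL_\gamma/X-1}{\delta}\Bigr).
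\]

\emph{The exceptional set.} Call $(z,w)$ \emph{bad} at $X$ if, for some $I$, some $0\leq j\leq\log_2X$, some dyadic $\Delta\in[\delta_0,\delta_1]$ and some $t\in[1/8,2]$, we have
\begin{equation}\label{bad}
N(t;2R\Delta)\leq R^2X\Delta\qquad\text{and}\qquad|F_I[\psi_j,\Delta](t)|\geq X\Delta/R.
\end{equation}
Fix $I,j,\Delta$ and suppose that \eqref{bad} holds. For $|t'-t|\leq c\Delta R^{-3}$, with $c$ a small constant, we have $N(t';R\Delta)\leq N(t;2R\Delta)$. So the derivative of $F_I[\psi_j,\Delta]$ is $O(R^2X)$ in this range, and throughout it
\begin{equation}\label{bad2}
N(t';R\Delta)\leq\Lambda:=R^2X\Delta,\qquad|F_I[\psi_j,\Delta](t')|\geq X\Delta/2R.
\end{equation}

Let $\Omega=\{t\uu(\zeta):\zeta\in\Dcal,\;1/20\leq t\leq3\}$. For Theorem~\ref{thm1}, let $\Ecal$ be the set of $(u,v)=(t_1\uu(z),t_2\uu(w))\in\Omega\times\Omega$ for which \eqref{bad2} holds with $t'=t_1t_2$. For Theorem~\ref{thm2}, let $\Ecal$ be the corresponding set of $v\in\Omega$, with $u=\uu(z)$. In both cases, the centres that satisfy \eqref{bad} for some $t$ have measure $O(R^3\Delta^{-1}\meas\Ecal)$.

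We apply Proposition~\ref{prop:dec} in the variable $v$, followed by Lemma~\ref{lem:both} or Lemma~\ref{lem:one} with $\delta=R\Delta$. This gives $\meas\Ecal\ll R^{11}(X\Delta)^{-4}\Mcal$, where
\[
\Mcal=R^{15}\times
\begin{cases}
X\Delta+(X\Delta)^4\Delta^{21/20}&\text{if }b=1/4,\\
X\Delta+(X\Delta)^4\Delta^{3/2}+(X\Delta)^3\Delta^{1/2}&\text{if }b=1/3.
\end{cases}
\]
There are $O(R^3)$ choices of $I,j,\Delta$. Hence the bad centres have measure
\[
\ll R^{32}\bigl(X^{-3}\delta_0^{-4}+\delta_1^{1/20}\bigr),
\]
with an additional term $R^{32}X^{-1}\delta_0^{-3/2}$ when $b=1/3$. In either case this is
\[
\ll R^{32}(X^{-\eps/2}+X^{-a/40})\ll X^{-18\nu},
\]
which is summable over dyadic $X$. By the Borel--Cantelli lemma, almost all centres are bad at only finitely many $X$. We fix such centres and a sufficiently large $X$. From now on constants may depend on $z,w$.

\emph{Descent to small scales.} Let $t\in[1/8,2]$. In $F_I[\phi_k,\delta_1](t)$ we may extend the sum to all of $\Gamma$ with a negligible error, by the rapid decay of $\phi_k$. Partial summation and \eqref{coarse} then give, uniformly in $k$,
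\begin{equation}\label{low}
\frac{F_I[\phi_k,\delta_1](t)}{\delta_1}=\frac{|\Theta_z(I)|}{V}\frac Xt+O\Bigl(\frac{X^{1-a}}{\delta_1}\Bigr)=\frac{|\Theta_z(I)|}{V}\frac Xt+O\Bigl(\frac XR\Bigr).
\end{equation}

We claim that $N(t;\delta)\leq RX\delta/2$ for all dyadic $\delta\geq\delta_0$. For $\delta\geq\delta_1$ this follows from \eqref{coarse}. Let $\delta_0\leq\delta<\delta_1$ and assume the claim for all larger dyadic numbers. Then the first condition in \eqref{bad} holds for every dyadic $\Delta\in[\delta,\delta_1]$, so the second one fails. Applying \eqref{LP} with $2^k\delta=\delta_1$, together with \eqref{low}, we obtain
\begin{equation}\label{smooth}
\frac{F_I[\phi,\delta](t)}{\delta}=\frac{|\Theta_z(I)|}{V}\frac Xt+O\Bigl(\frac{X\log X}R\Bigr).
\end{equation}
Taking $I=S^1$ gives $N(t;\delta)\ll X\delta$, with a constant independent of $\delta$, and this completes the induction. In particular, \eqref{smooth} holds for $\delta=\delta_0$.

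\emph{Removing the smoothing.} Let $X/2\leq Y_1<Y_2\leq8X$. Integrating \eqref{smooth} with $\delta=\delta_0$ against $dt/t$ over $[X/Y_2,X/Y_1]$, we find
\begin{equation}\label{integrated}
\sum_{\substack{\gamma\in\Gamma_X\\\alpha_\gamma\in I}}\Psi(L_\gamma)=(Y_2-Y_1)\Bigl(\frac{|\Theta_z(I)|}{V}+O\Bigl(\frac{\log X}{R}\Bigr)\Bigr),\qquad
\Psi(L)=\int_{(L/Y_2-1)/\delta_0}^{(L/Y_1-1)/\delta_0}\frac{\phi(y)\,dy}{1+\delta_0y}.
\end{equation}
Put $h=RX\delta_0$. For $L\asymp X$ we have $0\leq\Psi(L)\leq1+O(\delta_0)$. Moreover, $\Psi(L)=1+O(\delta_0)$ on $[Y_1+h,Y_2-h]$, and $\Psi(L)=O(X^{-2})$ outside $[Y_1-h,Y_2+h]$.

Now let $X\leq Y<2X$ and $Y^{b+\eps}\leq H\leq Y$, so that $h\ll H/R$. Let $I_0$ be any arc. By Lemma~\ref{lem:approx}, there are arcs $I^\pm$ in our family (with $I^-$ possibly empty) such that $|\Theta_z(I^\pm)|=|I_0|+O(1/R)$ and, for $\gamma\in\Gamma_X$,
\[
\alpha_\gamma\in I^-\implies\theta(\gamma)\in I_0\implies\alpha_\gamma\in I^+.
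\]
We apply \eqref{integrated} with $I=I^\pm$, $Y_1=Y\mp2h$ and $Y_2=Y+H\pm2h$. Since $\cosh\rho(z,\gamma w)=L_\gamma+O(1)$, the two choices of sign give an upper and a lower bound, and we conclude that
\[
\Ncal_{z,w}(Y,H;I_0)=\frac{|I_0|}{V}H+O\Bigl(\frac{H\log X}{R}\Bigr).
\]
This holds for all sufficiently large $Y$, and the remaining values are absorbed by the implied constant. Theorems~\ref{thm1} and~\ref{thm2} follow, with $\eta=\nu/2$.\qed

\end{document}
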